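# One Bit of Advice per Request Makes k-Server Constant-Competitive

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that one bit of advice per request gives the $k$-server problem a constant competitive ratio, for every $k$ and on every metric space. The best previous ratio with $b$ bits per request was $O((\log k)/b)$. More generally, any rate $b\in(0,1]$ gives ratio $O(b^{-1}\log(2/b))$, whereas sublinear advice is known not to give a ratio independent of $k$. We also show that $O(\log\log k+1/\varepsilon)$ bits per request give ratio $1+\varepsilon$.

The advice need not be reliable. In the model of randomly infused advice, a one-bit buffer and any positive infusion probability give a ratio independent of $k$ on every bounded metric space, provided that the algorithm may remember the buffer.

## 1 Introduction

Competitive analysis compares an online algorithm with an optimum that knows the future. Advice models ask how much of that knowledge is needed. In the classical models, an oracle supplies a limited number of correct bits [3, 10]. Emek, Gil, Pacut and Schmid [11] proposed a noisy alternative, *randomly infused advice* (RIA), in which the oracle overwrites the algorithm's random bits with probability $\alpha$ in each round. They analyze paging, uniform metrical task systems and set cover, and they name the $k$-server problem as a further target.

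Behind both models lies one question: how much good fortune removes the dependence of the competitive ratio on the size of the problem?

For $k$-server on general metrics, this question goes back to the introduction of per-request advice [10]. An optimal solution is described by $\lceil\log k\rceil$ bits per request. With $b$ bits per request, the best known ratio is $O((\log k)/b)$ [2, 20]. So the known algorithms reach a constant ratio only when they receive a constant fraction of that full description. No lower bound showed this to be necessary.

We show that a single bit suffices.

### 1.1 Our Contribution

Throughout, $n$ is the number of requests, logarithms are binary, and the constants hidden in $O(\cdot)$ are absolute.

**Perfect advice.** Our main result is the following.

**Theorem 1.1.** *For every metric space, every $k$ and every integer $\mu\ge1$, there is a deterministic $k$-server algorithm that reads $O((n/\mu+k)\log 2\mu)$ advice bits and pays at most $263\mu\cdot\mathrm{OPT}$.*

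In particular, for every $b\in(0,1]$, the ratio $O(b^{-1}\log(2/b))$ is achievable with $bn+O(k\log(2/b))$ bits. Mikkelsen [18] proved that with $o(n)$ bits the ratio is $\Omega(\log k)$, already for paging. Hence a ratio independent of $k$ is achievable exactly when the advice has positive rate.

With slightly more advice, the ratio approaches one.

**Theorem 1.2.** *For every metric space, every $k\ge4$ and every $\varepsilon\in(0,1]$, there is a deterministic $k$-server algorithm that reads $O(n(\log\log k+1/\varepsilon)+k)$ advice bits and pays at most $(1+\varepsilon)\mathrm{OPT}$.*

Exact optimality requires $\Omega(\log k)$ bits per request [2].

**Randomly infused advice.** The buffer in [11] has unlimited size, so that paper forbids the algorithm to remember it. We make the opposite restriction: the algorithm has memory, but the buffer holds one bit.

**Theorem 1.3.** *For every metric space of finite diameter, every $k$ and every $\alpha_0\in(0,1]$, there is a $k$-server algorithm with RIA and a one-bit buffer whose competitive ratio is $O(\alpha_0^{-2}\log(2/\alpha_0))$ for all infusion parameters $\alpha\ge\alpha_0$.*

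Taking $\alpha_0=1$ gives a constant ratio in the model of [10], with exactly one bit in each round.

**Technique.** The advice does not describe the optimal solution. It gives prices to waiting servers, and each request samples a server according to these prices. The prices come from an entropy-regularized matching problem. By the van der Waerden inequality, the samples fit together into a cheap solution with probability $2^{-O(n)}$, and this much luck can be bought with $O(n)$ bits.

A price costs about $\log\log K$ bits when $K$ servers compete for a request. This yields Theorem 1.2. For Theorem 1.1, we let nearby servers share a price, and we make the groups larger where the competition is greater. The groups must be formed while servers come and go, and without spending advice on their membership. A small part of the instance is left over and is solved recursively.

### 1.2 Novelty and Additional Related Work

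**Advice for $k$-server.** The problem is due to Manasse, McGeoch and Sleator [16]. Emek, Fraigniaud, Korman and Rosén [10] obtained ratio $k^{O(1/b)}$ with $b$ bits per request. Böckenhauer, Komm, Královič and Královič [2] improved this to $O((\log k)/b)$, and Renault and Rosén [20] improved the constant. To our knowledge, this remained the best bound for general metrics.

Constant ratios with constantly many bits per request were known for special spaces, such as the Euclidean plane [2], trees [20] and graphs of bounded treewidth [13]. See [4] for a survey, and [7] for a recent model of unreliable guidance.

Without advice, the deterministic ratio is $k$ [6] and the worst-case randomized ratio is $\Theta(\log^2k)$ [5, 19]. We use none of these results.

**Earlier ideas that we use.** Proportional allocation by weights, and its connection to entropy, appear in [1], and such weights serve as predictions in [14]. Linear advice gives near-maximum online bipartite matchings [8]. Bounding a permanent by matrix scaling is from [15]. Opening facilities at dense balls follows the spirit of [17]. Replacing random choices by an index into a short list follows [2], as does serving requests by round trips.

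## 2 Online Algorithms with Advice

### 2.1 The k-Server Problem

There are $k$ servers in a metric space with distance $d$. Each request is a point to which some server must move, and the cost is the total distance traveled. A *schedule* names, for each request, one server that moves to it, possibly through distance zero. Some schedule is optimal. An algorithm may also make additional moves. A *round trip* serves a request with the nearest server and then returns that server.

In the tape model [3], an oracle that knows the input writes a bit string, which the algorithm reads as it likes. As usual, computation is unrestricted.

We prove slightly more than competitiveness. An algorithm *$\rho$-tracks* if, for every request sequence and every schedule of cost $Z$, some tape makes it pay at most $\rho Z$ and end in the final configuration of that schedule. The algorithms of Theorems 1.1 and 1.2 track with the stated ratios and advice bounds.

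In the RIA model with a one-bit buffer, the oracle offers a bit in each round. Independently across rounds, the algorithm receives this bit with probability $\alpha$ and a uniformly random bit otherwise. Here the competitive ratio refers to expected cost and allows an additive constant independent of the requests.

### 2.2 Matching Streams

A *stream* is a finite sequence of events. Each event is a *supply* or a *demand* and has a location. A *matching* of the stream is a bijection that gives every demand an earlier supply. Its cost is the total length of its edges. Under a matching $M$, a supply $s$ is *alive* from its arrival up to and including its demand $M(s)$, and then it *dies*.

A schedule defines a stream. Start with a supply at each initial server position. For each request, append a demand and then a supply at the requested point. Finally, delete the $k$ supplies at which the schedule leaves its servers for good. The schedule is a matching of this stream.

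Conversely, any online matching of the stream is a $k$-server solution, because a server waits at every unused supply. This solution ends in the same configuration as the schedule.

### 2.3 From Good Fortune to Advice

We design randomized algorithms that succeed with exponentially small probability. Such an algorithm *guesses a hint* by tossing fair coins, so hints of total length $H$ are all correct with probability $2^{-H}$. Unbounded integers are guessed in unary. An algorithm that gets stuck after a wrong guess serves the remaining requests arbitrarily.

**Lemma 2.1.** *Let $1/\varepsilon$ be a positive integer and let $\rho\ge1$. Consider a randomized online algorithm that is told integers $n$ and $S$ with $n/\varepsilon\le S\le3n/\varepsilon$. Suppose that on every instance with integer distances and at most $n$ requests, and for every schedule of cost at most $S$, it pays at most $\rho S$ and ends in the schedule's final configuration with probability at least $2^{-B(n)}$.*

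*Then on every metric space some deterministic algorithm $((1+\varepsilon)\rho+3\varepsilon)$-tracks with*
$$B(n)+O\big(k\log(2+n/k)+\log(2\rho/\varepsilon)\big)$$
*advice bits.*

*Proof.* Fix a schedule of cost $Z$. If $Z=0$, one bit tells the algorithm to stay put. Otherwise, let $\tau$ be the first round in which the schedule moves a distance $\ell\ge\varepsilon Z/n^2$. The advice gives $n$, $\tau$, the origin of this move, and the schedule's configuration just before it. That configuration is a set of $k$ among at most $n+k$ labeled points.

Before round $\tau$, the schedule moves less than $\varepsilon Z/n$ in total. The algorithm serves those rounds by round trips from the initial configuration and then moves to the given configuration. This costs at most $3\varepsilon Z$.

The advice also gives an integer $z$ such that $\gamma=2^z\ell$ lies in $(\varepsilon Z/2n,\ \varepsilon Z/n]$, and the integer $S=\lfloor Z/\gamma\rfloor+n$. Then $n/\varepsilon\le S\le3n/\varepsilon$. From round $\tau$ on, use the distance
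$$d'=\min\{\lceil d/\gamma\rceil,\ \lfloor\rho S\rfloor+1\},$$
which satisfies the triangle inequality. The rest of the schedule has $d'$-cost at most $S$. A run of $d'$-cost at most $\rho S$ uses no truncated distance, so its true cost is at most $\gamma\rho S\le(1+\varepsilon)\rho Z$.

For given $n$ and $S$, there are at most $Q=n(\rho S+2)^{(n+k)^2}k^n$ pairs consisting of a distance table and a schedule. Draw $\lceil2^{B(n)}(1+\ln Q)\rceil$ independent outcomes of the algorithm's entire randomness. By a union bound, with positive probability every pair has a successful outcome in this list. Fix such a list in advance, and let the advice give the index of a successful outcome. All the data fit in the stated number of bits. ∎

## 3 Prices

We use the theorem of Egorychev and Falikman [9, 12]: a doubly stochastic $m\times m$ matrix has permanent at least $m!/m^m\ge e^{-m}$. The following consequence is standard.

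**Lemma 3.1.** *If $P$ is a doubly stochastic $m\times m$ matrix and $A\ge0$ has the same support, then*
$$\ln\operatorname{per}A\ge-m+\sum_{P_{xy}>0}P_{xy}\ln(A_{xy}/P_{xy}).$$

*Proof.* By Birkhoff's theorem, every positive entry of $A$ lies on a positive diagonal. Such a matrix can be written as $A_{xy}=g_xQ_{xy}h_y$ with $g,h>0$ and $Q$ doubly stochastic [21]. Put $G=\sum_x\ln g_x+\sum_y\ln h_y$. Then $\ln\operatorname{per}A\ge G-m$. The sum in the statement equals $G+\sum P_{xy}\ln(Q_{xy}/P_{xy})$, which is at most $G$ because $\ln x\le x-1$. ∎

**Allocation problems.** An *allocation problem* has $m\ge1$ demands and a set of *batches*. Batch $\beta$ has a positive integer size $|\beta|$ and a positive integer *level* $j_\beta$. The sizes sum to $m$.

Each demand $t$ has a set $C(t)$ of *candidate* batches. It has a *direct cost* $a_{t\beta}\ge0$ for each candidate and a *repair cost* $c_{t\beta}\ge0$ for each batch. We assume that for some $\eta\in(0,1]$ and all $t$,
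$$\sum_{\beta\in C(t)}e^{-2j_\beta}\le\eta,\qquad c_{t\beta}\le a_{t\beta}+1/\eta\quad(\beta\in C(t)).\tag{1}$$

An *allocation* sends each demand either directly to a candidate or by repair to any batch, so that each $\beta$ receives exactly $|\beta|$ demands. Its cost is the sum of the corresponding costs. Its *pattern* is the set of pairs $(t,\beta)$ that it uses directly.

**Lemma 3.2.** *Let $\varepsilon\in(0,1]$, and suppose that some allocation costs at most $F$. There are real numbers $u_t$, real prices $v_\beta$, and a family $\mathcal A$ of allocations of cost at most $(1+\varepsilon)(F+4m)$, such that the numbers*
$$p_{t\beta}=\exp\big(j_\beta(u_t-v_\beta-a_{t\beta}-2)\big)\qquad(\beta\in C(t))$$
*satisfy the following.*

1. *$\sum_{\beta\in C(t)}p_{t\beta}\le1$ for every $t$.*
2. *If an allocation in $\mathcal A$ sends $t$ directly to $\beta$, then $v_\beta\le v_{\beta'}+c_{t\beta'}$ for every batch $\beta'$.*
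3. *$\sum_\pi\prod_{(t,\beta)\in\pi}p_{t\beta}\ge e^{-4m/\varepsilon}$, where $\pi$ ranges over the distinct patterns of $\mathcal A$.*

*Proof.* A fractional allocation has direct amounts $p_{t\beta}\ge0$ and repair amounts $f_{t\beta}\ge0$, totaling $1$ at each demand and $|\beta|$ at each batch. Its linear cost is $\sum a_{t\beta}p_{t\beta}+\sum c_{t\beta}f_{t\beta}$. Minimize the linear cost plus
$$\sum_t\sum_{\beta\in C(t)}\varphi_{j_\beta}(p_{t\beta}),\qquad\varphi_j(p)=\tfrac1j\,p(\ln p-1)+2p.$$

There is a feasible point with all variables positive: every demand sends $|\beta|/m$ to $\beta$, split among the available modes. Since $\varphi_j'(0^+)=-\infty$, all direct amounts are positive at the optimum. The constraints are linear, so Lagrange multipliers $u_t,v_\beta$ exist. The optimality conditions give the stated formula for $p_{t\beta}$, and hence item 1. They also give
$$u_t-v_\beta\le c_{t\beta}\qquad\text{for all }t,\beta.\tag{2}$$

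We have $\varphi_j(0)=0$, $\varphi_j(1)\le2$ and $\varphi_j\ge-e^{-2j}$. Comparing with the given allocation and using (1), the optimum has linear cost at most $F+3m$.

Whenever $p_{t\beta}<e^{-2j_\beta}$, move this amount to $f_{t\beta}$. By (1), this adds at most $1$ per demand to the linear cost. Call the result $(p',f')$. Its linear cost is at most $F'=F+4m$. If $p'_{t\beta}>0$, then $v_\beta\le u_t-a_{t\beta}\le u_t$.

Give each allocation a *mass*, namely the product of the values of $p'$ and $f'$ that it uses. The masses sum to at most $1$. Let $\mathcal A$ consist of the allocations of positive mass and cost at most $(1+\varepsilon)F'$. Item 2 follows from $v_\beta\le u_t$ and (2).

For item 3, put $\theta=2m/(\varepsilon F')$. Form two $m\times m$ matrices with a row for each demand and $|\beta|$ identical columns for each batch. Their entries are
$$P_{t\beta}=\frac{p'_{t\beta}+f'_{t\beta}}{|\beta|},\qquad A_{t\beta}=\frac{p'_{t\beta}e^{-\theta a_{t\beta}}+f'_{t\beta}e^{-\theta c_{t\beta}}}{|\beta|},$$
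where the direct term is absent for non-candidates. The matrix $P$ is doubly stochastic. Lemma 3.1 and the concavity of the logarithm give $\operatorname{per}A\ge e^{-m-\theta F'}$.

In the expansion of the permanent, each allocation appears with coefficient $\prod_\beta|\beta|!/|\beta|^{|\beta|}\le1$. Therefore
$$\sum_{\text{allocations}}\text{mass}\cdot e^{-\theta\cdot\text{cost}}\ge e^{-m-\theta F'}.$$
Allocations outside $\mathcal A$ contribute at most $e^{-\theta(1+\varepsilon)F'}=e^{-\theta F'-2m}$. So $\mathcal A$ has mass at least
$$e^{-\theta F'}(e^{-m}-e^{-2m})\ge e^{-2m/\varepsilon-2m}\ge e^{-4m/\varepsilon}.$$
Finally, the allocations with a given pattern $\pi$ have total mass at most $\prod_{(t,\beta)\in\pi}p_{t\beta}$, since each demand's repair amounts sum to at most $1$. ∎

**The sampling rule.** Round each price up to $\hat v_\beta=\lceil j_\beta v_\beta\rceil/j_\beta$. Given a demand $t$ and a nonempty set $D\subseteq C(t)$, choose $\beta\in D$ with probability
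$$\exp\big(j_\beta(\hat u-\hat v_\beta-a_{t\beta}-2)\big),$$
where $\hat u$ is the unique number that makes these probabilities sum to $1$.

**Lemma 3.3.** *The rule chooses each $\beta\in D$ with probability at least $p_{t\beta}/e$. If the rounded prices in $D$ differ pairwise by less than $R/2$, for an integer $R$, then the rule needs only their residues modulo $R$. The residue of $\hat v_\beta$ has $j_\beta R$ possible values.*

*Proof.* With $u_t$ in place of $\hat u$, the sum is at most $1$, by item 1 and $\hat v\ge v$. Thus $\hat u\ge u_t$, and the first claim follows from $j_\beta(\hat v_\beta-v_\beta)\le1$. The rule is invariant under a common shift of the rounded prices, and the residues determine their differences. ∎

## 4 Near-Optimal Service

*Proof of Theorem 1.2.* We verify the hypothesis of Lemma 2.1, with $1/\varepsilon$ an integer. Put $\lambda=\lceil\ln k\rceil+1$ and $L=\lambda/\varepsilon$.

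Cut the requests into phases of $k$ requests, the last possibly shorter. Each phase will start and end in the schedule's configurations. Consider a phase with $m$ requests, on which the schedule pays $Z$. Its stream has $m$ supplies and $m$ demands, and $k+m$ hint bits identify the deleted supplies.

Make every supply a batch of size $1$ and level $\lambda$. The candidates of $t$ are the earlier supplies within distance $L$, and their direct costs are their distances. The repair cost of an earlier supply is its distance plus $\lambda$. The repair cost of a later supply is set above the cost bound of Lemma 3.2. Condition (1) holds with $\eta=1/\lambda$.

The schedule gives an allocation of cost at most $F=(1+\varepsilon)Z$: use its edges of length at most $L$ directly and repair the others. Apply Lemma 3.2, and fix one allocation in $\mathcal A$ for each pattern. Each is a matching of the stream and has at most $(4Z+8m)/\lambda$ repairs.

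The algorithm proceeds as follows.

- At a supply, it guesses whether the supply is used directly, and its rounded price modulo $R=8L+3$.
- At a demand, it guesses whether the demand is repaired. If so, it guesses the index of the supply.
- Otherwise, it applies the sampling rule to the set $D$ of arrived, unused supplies within distance $L$ that were marked for direct use.

Suppose that the run has followed one of the fixed allocations until demand $t$, and let $s,s'\in D$. The allocation uses $s$ directly at some demand $t'\ge t$, and $d(s',t')\le3L$. Item 2 gives $v_s\le v_{s'}+4L$. So the rounded prices in $D$ differ by at most $4L+1$, and Lemma 3.3 applies.

An index has $O(\lambda)$ bits, so the hints have total length $H=O(k+Z+m\log(\lambda/\varepsilon))$. Runs that follow different patterns are disjoint events. By item 3, the phase succeeds with probability at least $2^{-H}e^{-m}e^{-4m/\varepsilon}$.

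Since $S\le3n/\varepsilon$, all phases succeed with probability $2^{-O(n(\log\log k+1/\varepsilon)+k)}$. The cost is then at most $(1+\varepsilon)^2S+8n\le(1+11\varepsilon)S$. Apply Lemma 2.1 and rescale $\varepsilon$. ∎

## 5 A Constant Ratio with Constant Advice

The heart of the proof is the following lemma. The *weight* of a matching is the sum of $1+\ell$ over its edge lengths $\ell$.

**Lemma 5.1.** *There are an absolute constant $C_1$ and a randomized online procedure with the following property. Let a stream have a matching $M$ with $N$ edges, each of length at most $1$. With probability at least $2^{-C_1N}$, all of the following hold.*

1. *The procedure matches some demands to supplies at distance at most $9$. It passes every other event, on arrival, to a residual stream.*
2. *The residual stream has a matching $M'$ of weight at most $N/4$.*
3. *There are pairwise disjoint sets $R(s)$ of residual supplies, one for each supply $s$, with this property. At any moment between events when $s$ is alive under $M$, some supply within distance $8$ of $s$ is either held unused by the procedure, or lies in $R(s)$ and is alive under $M'$.*

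Sections 5.1–5.3 define structures from $M$, offline. Section 5.4 shows that the procedure can guess them with $O(N)$ bits. Unless stated otherwise, "alive" refers to $M$. Put $J=12$.

### 5.1 Facilities

Process the events in order. When a supply $s$ arrives, its *core* is the set of alive supplies within distance $2$ that have not yet been reserved, including $s$. Let $j=\lfloor\log|\text{core}|\rfloor$.

**Opening.** Suppose that $j>J$ and that no open facility of level at least $j$ has its center within distance $4$ of $s$. Then open a facility of level $j$ centered at $s$, and sort the core by time of death.

- The first $2^{j-1}$ supplies are the facility's *sponsors*. The facility closes when its last sponsor dies.
- The facility *reserves* the last $j$ supplies. They are not sponsors, so they die after it closes.

**Joining.** Next, $s$ joins the open facility of highest level whose center is within distance $4$, with ties going to the oldest. If there is none, $s$ forms a private facility of level $J$, centered at $s$. A private facility is never open and reserves nothing.

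At the end of the stream, the *members* of a facility are the supplies that joined it and were never reserved.

**Lemma 5.2.** *For $j>J$, there are at most $N/2^{j-1}$ facilities of level $j$. At any time and for any $j\ge J$, fewer than $2^{j+1}$ alive members of level-$j$ facilities lie within distance $1$ of any given point.*

*Proof.* Suppose that $x$ sponsors two facilities of the same level. When the later one opens, $x$ is alive, so the earlier one is open. Their centers are within distance $4$, which contradicts the opening rule. Thus the sponsor sets of one level are disjoint.

For the second claim, let $s$ be the last of these members to arrive. All of them lie in its core. The facility that $s$ joined has level at least $\lfloor\log|\text{core}|\rfloor$. ∎

In particular, the levels of the non-private facilities sum to at most
$$\sum_{j>J}\frac{jN}{2^{j-1}}=\frac{2(J+2)}{2^J}N\le\frac N{128}.\tag{3}$$

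### 5.2 Batches

Consider a facility of level $j$. List its members as $s_1,\dots,s_q$ in order of arrival. List their demands under $M$ as $t_1,\dots,t_q$, also in order of arrival. Then $t_i$ comes after $s_i$, because $t_1,\dots,t_i$ are matched to $i$ distinct members. Members lie within distance $4$ of the center, and their demands lie within distance $5$.

If $q\ge1$, call $s_1$ the *guard*. It will serve $t_q$. This deals with private facilities completely.

Now let $j>J$. Let $x_1,\dots,x_j$ be the reserved supplies, and put $h=\min\{j,\max\{q-1,0\}\}$. *Set aside* the edges
$$(x_i,t_i),\quad(s_{q-h+i},M(x_i))\quad(i\le h),\qquad(x_i,M(x_i))\quad(h<i\le j).$$
These edges respect time. Indeed, the reserved supplies are present when the facility opens, members arrive while it is open, and $M(x_i)$ comes after it closes. Each edge has length at most $7$, and there are at most $2j$ of them. By (3), all set-aside edges together have weight at most $N/8$.

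Members remain only if $q-1>j$. They are then $s_2,\dots,s_{q-j}$, and the remaining demands are $t_{j+1},\dots,t_{q-1}$. Cut these members into consecutive *batches* of size $j$, the last possibly smaller. Each batch has the level and center of its facility. The batch containing $s_i$ *owns* the demand $t_{i+j-1}$.

A batch that starts at $s_i$ contains no member beyond $s_{i+j-1}$. Hence all its members arrive before the first demand it owns. This is the purpose of the reserved supplies.

The *window* of a batch runs from its first owned demand to its last. The windows of one facility are disjoint. By (3),
$$\sum_\beta j_\beta\le2N.\tag{4}$$

### 5.3 Candidates

The procedure will not know which members are alive, so it keeps an approximation. Each member leaves a *marker* at its location on arrival.

At each demand $t$, consider every level $j$ that has more than $2^{j+2}$ markers within distance $1$ of $t$. Inspect those markers, and erase the ones whose members are dead. By Lemma 5.2, an inspection erases more than half of the markers it inspects. So at most $2N$ marker inspections occur in total.

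A facility is *visible* from $t$ if, after this step, it has a marker within distance $1$ of $t$. Three facts follow.

- At most $2^{j+2}$ facilities of level $j$ are visible.
- Their centers lie within distance $5$ of $t$.
- Every facility is visible from each of its own demands $t_i$.

We now define an allocation problem on the $m\le N$ owned demands. If $m=0$, this step is omitted. Let $C(t)$ consist of the batches of visible facilities whose windows contain $t$. Direct costs are zero. Put
$$c_{t\beta}=\begin{cases}64\,\big(5+d(t,\text{center of }\beta)\big)&\text{if the window of }\beta\text{ starts at or before }t,\\8N+1&\text{otherwise.}\end{cases}$$
Condition (1) holds with $\eta=1/640$, because candidates have $c_{t\beta}\le640$ and $\sum_{j>J}2^{j+2}e^{-2j}\le1/640$.

Sending each demand directly to its owner costs $0$. Apply Lemma 3.2 with $F=0$ and $\varepsilon=1$. Every allocation in $\mathcal A$ costs at most $8N$, so it repairs only to batches whose windows have started. Fix one allocation for each pattern.

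For a fixed allocation, *keep* as many members of each batch as the batch has direct demands, and *release* the others. Match the repaired demands to released members of their assigned batches. Each such edge respects time and has weight at most $c_{t\beta}/64$, so these edges weigh at most $N/8$ in total. Together with the set-aside edges, they form $M'$.

### 5.4 The Online Procedure

*Proof of Lemma 5.1.* We describe the procedure, with the hints that are correct for one of the fixed allocations.

**At a supply,** the procedure does the following.

1. It guesses whether a facility opens and, if so, its level.
2. It guesses whether the supply is ever reserved. If so, it passes the supply on and is done with this event.
3. It applies the joining rule to the non-private facilities not yet known to be closed, and guesses whether the selected facility is still open. If not, it discards that facility and repeats. Then it places a marker.
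4. It guesses whether the member is a guard, set aside, kept or released. It holds guards and kept members, and passes the others on.

Each facility is discarded at most once. By (3), these hints have total length $O(N)$.

**At a demand $t$,** the procedure first updates the markers, guessing one bit per inspected marker. It then guesses which of the following cases applies.

- *The demand is set aside.* The procedure passes it on.
- *The demand is the last one of its facility.* The procedure guesses the facility and uses its guard.
- *The demand is owned by a batch.* The procedure continues with the steps below.

If $t$ is the first demand of its owner, the procedure *announces* that batch. It guesses the facility and the batch's rounded price modulo $4096$. The batch consists of the facility's $j$ earliest kept or released members that are in no announced batch, or all of them if there are fewer.

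Next, the procedure guesses whether $t$ is repaired and, if so, passes it on. Otherwise, let $D$ be the set of announced batches of visible facilities that still have an unused kept member. The procedure applies the sampling rule to $D$ and uses a kept member of the chosen batch.

A visible facility of level $j$ is specified by $O(j)$ bits, and so is a price residue. By (3) and (4), all hints together have length at most some $H=O(N)$, whichever allocation is being followed.

**Success probability.** Suppose that the run has followed the allocation until a direct demand $t$. The batch that the allocation assigns to $t$ belongs to $D$.

Any $\beta\in D$ has an unused kept member, so the allocation sends some demand $t'\ge t$ directly to $\beta$. As $t'$ lies in the window of $\beta$ and this window has started, $t$ lies in it too. Thus $D\subseteq C(t)$.

For any $\beta'\in D$, the demand $t'$ is within distance $15$ of the center of $\beta'$, by way of the center of $\beta$ and $t$. Item 2 of Lemma 3.2 gives $v_\beta\le v_{\beta'}+1280$. So Lemma 3.3 applies with modulus $4096$.

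The run therefore follows the allocation with pattern $\pi$ with probability at least
$$2^{-H}e^{-N}\prod_{(t,\beta)\in\pi}p_{t\beta}.$$
These events are disjoint. By item 3 of Lemma 3.2, their total probability is at least $2^{-H}e^{-5N}$.

**The three properties.** Every edge chosen by the procedure has length at most $4+5=9$. The matching $M'$ has weight at most $N/8+N/8$.

For the third property, a facility's guard is held from the arrival of $s_1$ until $t_q$. This period covers the life of every member, and members lie within distance $8$ of the guard. So we take $R(s)=\emptyset$ for members.

For a reserved supply $x_i$ with $i>h$, take $R(x_i)=\{x_i\}$. For $i\le h$, take $R(x_i)=\{x_i,s_{q-h+i}\}$. Before $t_i$, the supply $x_i$ is alive under $M'$. Between $t_i$ and $t_q$, the guard is held. From then until $M(x_i)$, the supply $s_{q-h+i}$ is alive under $M'$. All three lie within distance $6$ of $x_i$. ∎

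### 5.5 Arbitrary Lengths

Fix a matching $M$ and a run of an algorithm. The *lag* of a supply $s$ is the largest distance from $s$ to the nearest arrived and unused supply, over the moments between events when $s$ is alive under $M$.

**Lemma 5.3.** *There are an absolute constant $C_2$ and a randomized online algorithm such that, on every stream with a matching $M$ of weight at most $W$, with probability at least $2^{-C_2W}$ the algorithm outputs a matching of cost at most $36W$ and the lags sum to at most $32W$.*

*Proof.* The *class* of an edge of $M$ is the least integer $i\ge0$ such that its length is at most $2^i$. If class $i$ has $N_i$ edges, then $\sum_i2^iN_i\le2W$.

The algorithm guesses the class of every event, using $\sum_i2(i+1)N_i\le4W$ bits in total. It runs Lemma 5.1 on each class independently, with distances divided by $2^i$. It passes all residual events to one independent copy of itself.

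With probability at least $2^{-(4+C_1)W}$, the classes are correct and all these procedures succeed. Their edges then cost at most $9\sum_i2^iN_i\le18W$. In the original units, the combined residual matching has weight at most $\sum_i2^iN_i/4\le W/2$.

Condition on such an outcome and apply induction to the residual stream. The induction ends when $W<1$, since the stream is then empty. With $C_2=2(4+C_1)$, the probability bound follows. The total cost is at most $18W+36W/2=36W$.

A supply $s$ of class $i$ has lag at most $8\cdot2^i$ plus the sum of the residual lags over $R(s)$. These sets are disjoint, so the lags sum to at most $16W+32W/2=32W$. ∎

*Proof of Theorem 1.1.* We verify the hypothesis of Lemma 2.1 with $\varepsilon=1$.

For each server of the schedule, call every $\mu$-th request that it serves an *anchor*, and also its last request. There are at most $m=n/\mu+k$ anchors. The algorithm declares each request an anchor with probability $1/(2\mu)$. It is right throughout with probability at least $(2\mu)^{-m}2^{-n/\mu}$.

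Form the stream of the anchors alone. Guessing its deleted supplies takes at most $m+k$ bits. By the triangle inequality, the schedule induces a matching of this stream of cost at most $S$. In units of $S/m$, this matching has weight at most $2m$.

Run Lemma 5.3 in these units. With probability at least $2^{-2C_2m}$, the anchors cost at most $72S$ and the lags sum to at most $64S$.

Serve every other request by a round trip. Such a request occurs during the life of the supply $s$ given by its server's previous anchor or initial position. Its cost is at most twice the sum of its distance from $s$ and the lag of $s$. Its distance from $s$ is at most the length of the schedule's path from $s$ to the next anchor. Each supply accounts for at most $\mu-1$ such requests, so the total cost is at most
$$72S+2(\mu-1)(S+64S)\le130\mu S.$$

The algorithm ends in the schedule's final configuration, and it succeeds with probability $2^{-O(m\log2\mu)}$. Lemma 2.1 gives ratio $260\mu+3\le263\mu$. Its additional advice is within the claimed bound, because $k\log(2+n/k)=O(n/\mu+k\log2\mu)$. ∎

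## 6 Randomly Infused Advice

*Proof of Theorem 1.3.* Fix an optimal schedule. Cut the rounds into blocks $0,1,2,\dots$ of lengths $N_i=2^ik\mu$.

The *message* for block $i\ge1$ has two parts. The first is the schedule's configuration at the start of the block, given as a subset of the at most $k+N_i$ points seen by then. The second is the tape with which the algorithm of Theorem 1.1 tracks the schedule through the block. The message has length $O((N_{i-1}/\mu)\log2\mu)$. Choose $\mu=O(\alpha_0^{-2}\log(2/\alpha_0))$ so that this is at most $\alpha_0^2N_{i-1}/16$, and pad messages to a common length.

Write $N=N_{i-1}$. By Hoeffding's inequality, a Hamming ball of radius $N/4$ contains at most an $e^{-N/8}$ fraction of $\{0,1\}^N$. So greedy selection gives a code with at least $e^{N/8}$ words at pairwise distance at least $N/4$, which is enough for all messages. During block $i-1$, the oracle offers the codeword of message $i$. The algorithm decodes to the nearest codeword in use.

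Each bit is received correctly with probability $(1+\alpha)/2$, independently. By Hoeffding's inequality again, a fixed wrong codeword is at least as close as the correct one with probability at most $e^{-\alpha_0^2N/8}$. A union bound shows that decoding fails with probability at most $e^{-\alpha_0^2N/16}$.

At the start of block $i$, the algorithm moves to the decoded configuration and then follows the decoded tape. It serves requests arbitrarily in block 0 and whenever the decoded instructions are invalid.

If $i\ge2$ and messages $i-1$ and $i$ are both decoded correctly, the initial move is free. The block then costs at most $263\mu$ times the schedule's cost in it. Any other block costs $O(kN_i\Delta)$, where $\Delta$ is the diameter. The expected total cost of these other blocks is
$$O(k\Delta)\Big(N_0+N_1+\sum_{i\ge2}N_i\,e^{-\alpha_0^2N_{i-2}/16}\Big),$$
which is finite and independent of the requests. ∎

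## 7 Conclusions

Any positive rate of advice, even a noisy one, makes the competitive ratio of the $k$-server problem independent of $k$ (on bounded metrics, in the noisy case).

Three questions remain open. First, can ratio $1+\varepsilon$ be reached with a number of bits per request that depends only on $\varepsilon$? Second, what is the optimal dependence on a small rate $b$? Third, can the algorithms be made efficient? Our conversion from random choices to advice is nonconstructive. Our RIA algorithm also remembers its buffer, so Theorem 1.3 makes no claim about the randomness-oblivious algorithms of [11].
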